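# Eigenvalues of random matrices with exchangeable rows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a deterministic matrix and $P$ a uniform permutation matrix. We control the small singular values of $PA-z$, assuming only uniform integrability and that most rows and columns of $A$ are not carried by a single entry. This validates Girko's Hermitization for random matrices with exchangeable rows, with no independence, density or arithmetic assumption. We deduce a limiting spectral law for the directed configuration model, a single ring theorem for permutations, and two circular laws. One of these proves a conjecture of Adamczak, Chafaï and Wolff.

## 1. Introduction

For an $n\times n$ matrix $M$, let $\mu_M$ and $\nu_M$ be the empirical measures of its eigenvalues and of its singular values $s_1\ge\dots\ge s_n$. Girko's method finds the limit of $\mu_M$ from the limits of $\nu_{M-z}$, provided the small singular values of $M-z$ are controlled [BC]. For dependent entries, this control has been obtained model by model.

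### Previous results

- **Bounded degrees.** He and Huang [HH] recently proved the oriented Kesten–McKay law for random $d$-regular digraphs, for fixed $d\ge2$. Their proof uses integrality and reduction modulo primes. For irregular degree sequences, Bordenave and Zhu [BZ] bound the second eigenvalue from below while bypassing convergence of $\mu_M$, which to my knowledge has remained open. The sparse i.i.d. model is settled in [SSS].
- **Single ring theorem.** This is known for $UA$ with $U$ Haar unitary or orthogonal [GKZ, RV].
- **Independent rows.** Nguyen and Vu [NV] proved the circular law for dense sign rows of given sum. Li, Litvak and Yu [LLY] treat $0/1$ rows with $d$ ones when $\log^{2+\varepsilon}n\le d=o(n)$. Results for general rows [Ad, CP] need log-concavity or other geometric assumptions.
- **Exchangeable entries.** Adamczak, Chafaï and Wolff [ACW] proved the circular law for a shuffled standardized array with entries $O(n^{1/(10+\delta)})$. They conjectured that $O(n^{1/(2+\delta)})$ suffices.

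### New results

Call a deterministic sequence of complex matrices $A_n$ **admissible** if $\|A_n\|_{HS}^2=O(n)$ and there are $B_n$ with $\operatorname{rank}(A_n-B_n)=o(n)$ such that

$$\lim_{\beta\to0}\limsup_n\frac1n\sum_{l\le\beta n}s_l(B_n)^2=0,\tag{A1}$$

$$\lim_{c\to0}\limsup_n\frac1n\#\{\text{rows and columns }v\text{ of }B_n:\ \|v\|_2^2-\|v\|_\infty^2<c\}=0.\tag{A2}$$

**Theorem 1.** Let $(A_n)$ be admissible, $P$ a uniform permutation matrix, and $Z\subset\mathbb C\setminus\{0\}$ compact.

(a) $\displaystyle\int_Z\mathbb P\big(s_n(PA_n-z)\le e^{-n^{1/3}}\big)\,d^2z\to0$.

(b) There are $C,c>0$ such that for large $n$, all $z\in Z$ and all $0<\eta<1$,
$$\mathbb E\,\nu_{PA_n-z}([0,\eta])\le Ce^{-c\log^{1/3}(1/\eta)}+Cn^{-1/2}.$$

**Theorem 2.** Let $M_n$ be random matrices with exchangeable rows. Suppose that:

- every subsequence has a further subsequence that is almost surely admissible;
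- for almost every $z$, $\nu_{M_n-z}$ converges to a deterministic probability measure $\nu_z$.

Then $\mu_{M_n}$ converges to the probability measure $\mu$ with $\int\log|z-\lambda|\,d\mu(\lambda)=\int\log s\,d\nu_z(s)$ for almost every $z$.

Throughout, convergence of random measures is weak convergence in probability.

Condition (A2) cannot be dropped. For $A=\operatorname{diag}(0,1,\dots,1)$, the multiplicity of the eigenvalue $0$ of $PA$ is uniform on $\{1,\dots,n\}$. The condition does exclude digraphs with a positive fraction of vertices of in- or out-degree at most one, so Theorem 2 does not contain [SSS].

**Corollary 3 (prescribed degrees).** Consider the directed configuration model with all degrees $d_v^\pm\ge2$. Suppose the empirical law of $(d_v^+,d_v^-)$ converges and $d_v^+d_v^-$ is uniformly integrable. Then the eigenvalue distributions of the adjacency matrix and of the random walk matrix converge to deterministic limits, which depend only on the limiting degree law. For bounded degrees this also holds for the uniform simple digraph.

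**Corollary 4 (single ring).** Suppose $\|A_n\|=O(1)$ and $\nu_{A_n}\to\nu$, where $\nu$ is not a point mass. Suppose that for each $k$, the diagonal entries of $(A_n^*A_n)^k$ and of $(A_nA_n^*)^k$ have empirical variance $o(1)$. Then $\mu_{PA_n}$ converges to the single ring law of $\nu$. This is the Brown measure of $uh$, with $u$ a Haar unitary free from $h\sim\nu$, computed in [HL].

The diagonal condition is automatic for circulants. The conclusion also holds for $a_1P_1+\dots+a_dP_d$, with independent uniform $P_l$, fixed $d\ge2$ and arbitrary nonzero complex weights.

**Corollary 5 (independent rows).** Let $X=X^{(n)}\in\mathbb C^n$ satisfy $\mathbb E\|X\|^2/n\to1$. Suppose $(X^*HX-\operatorname{tr}H)/n\to0$ in probability for every deterministic sequence of Hermitian $H$ with $\|H\|\le1$. Let $f$ be deterministic with $\|f\|^2=O(n)$. Then the matrix whose rows are independent copies of $(X+f)/\sqrt n$ obeys the circular law.

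Examples are rows of 4-wise independent uniform signs, and uniform $0/1$ rows with $d$ ones, divided by $\sqrt{d(1-d/n)}$, for **any** $d\to\infty$ with $d\le n/2$.

**Corollary 6 (exchangeable entries).** Take $n^2$ real numbers with sum $0$, sum of squares $n^2$ and maximum modulus $o(\sqrt n)$. Arrange them uniformly at random in a matrix and divide by $\sqrt n$. Then the circular law holds.

This proves the conjecture of [ACW] under the optimal condition, since they observe that $O(\sqrt n)$ is not enough.

### Method

Parts of our argument parallel that of Nguyen and Vu [NV]. They absorb a fixed-sum constraint by adjoining the constant direction. They then split null vectors into almost constant and nondegenerate ones, and count the latter against their own small-ball probability at a radius found by pigeonholing. Like them, we adjoin the constant direction and treat almost constant vectors separately. Here the only randomness is one permutation, and we use dimension counts rather than their inverse Littlewood–Offord theorem.

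The reversal of a random transposition in Sections 5 and 7 follows [HH]. In place of finite fields, we use the fact that approximate relations at a generic $z$ persist at all nearby shifts.

## 2. Preliminaries

In Sections 2–7, $A=A_n$ is admissible, $B=B_n$, and $n$ is large. Constants may depend on the sequence, on $Z$, and on previously fixed parameters.

Let $\pi$ be a uniform permutation, viewed as matching columns to rows, and let $Pe_j=e_{\pi(j)}$. Put
$$M=P^{-1}A,\qquad Y_z=A-zP=P(M-z).$$
It suffices to prove Theorem 1 for $Y_z$. Since $A^T$ is admissible, every result also applies to $Y_z^T$.

We use the following notation.

- $Q(x,r)$ is $1/n$ times the largest number of coordinates of $x$ in a closed disc of radius $r$.
- *Mass* means sum of squared moduli.
- $\mathcal D=\{e_i-e_j:i,j\in[n]\}$, which includes $0$.
- $\Lambda=e^{\log^2n}$, and $\mathsf H$ is the binary entropy function.
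- *Overwhelming probability* means probability at least $1-e^{-cn}$.
- $\zeta$ is *regular* for a matrix if it is at distance at least $n^{-7}/2$ from the spectrum.

We need five facts from linear algebra.

**(F1)** A map of squared Hilbert–Schmidt norm $h$ has norm at most $\sqrt{h/(r+1)}$ on a subspace of codimension at most $r$.

**(F2)** If a matrix with at most $n$ columns has $d$ singular values $\ge\sigma$, then some $d$ columns have least singular value $\ge\sigma/n$. To see this, project on the top $d$ left singular vectors, take columns of maximal volume, and use Cramer's rule. In particular, a $d$-dimensional $V\subset\mathbb C^n$ has a set $J$ of $d$ coordinates with $\|v\|\le n\|v_J\|$ on $V$.

**(F3)** Let $N$ have order at most $2n$ and norm $O(n)$, and let $\zeta=O(1)$ be regular for $N$. Then $N-\zeta$ has $O(n/\log n)$ singular values below $1/\Lambda$, because $|\det(N-\zeta)|\ge n^{-O(n)}$.

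**(F4)** Let $D$ have domain $\mathbb C^m$ and $d$ singular values $\ge\sigma$, and let $F$ be a subspace. There is a subspace $V$ with $\dim V\le m-d+\dim F$ and $\operatorname{dist}(x,V)\le\sigma^{-1}\operatorname{dist}(Dx,F)$ for all $x$. This follows from the singular value decomposition.

**(F5)** If $\Pi$ is an orthogonal projection of rank $r$ on $\mathbb C^m$, there is a set $J$ of $\lfloor r/4\rfloor$ coordinates with $\|\Pi y\|^2\ge\frac r{4m}\|y\|^2$ for all $y\in\mathbb C^J$. This is Bourgain–Tzafriri restricted invertibility in the form of [SS], whose proof is unchanged over $\mathbb C$.

The hypothesis (A2) enters through the following bound. Suppose $\|v\|^2-\|v\|_\infty^2\ge c$, and $R$ omits each index independently with probability $q$. Then
$$\mathbb P(\|v_R\|^2\le\theta)\le\Big(\frac q{1-2\theta/c}\Big)^2\qquad(\theta<c/2).\tag{1}$$
Indeed, sort the coordinates by modulus and split them alternately into two groups. Each group has mass at least $c/2$. Apply Markov's inequality to the omitted mass in each.

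**Lemma 7.** Given $\varepsilon,c>0$, there is $\beta>0$ with the following property. For any row set $R$ and any subspace $F$ with $\dim F\le\beta n$, at most $\varepsilon n$ columns $j$ satisfy both $\|B_{R,j}\|\ge2c$ and $\operatorname{dist}(A_{R,j},F)\le c$.

*Proof.* Enlarge $F$ by the range of $(A-B)_{R,[n]}$. Each such $B_{R,j}$ has a projection of norm at least $c$ on the enlarged space. The total mass of these projections is at most $\sum_{l\le2\beta n}s_l(B)^2$. Now use (A1). ∎

## 3. Almost constant vectors

Fix $b\in\mathcal D$. Let $\mathcal W\subset\mathbb C^n\oplus\mathbb C^n$ be spanned by the graph $\{(x,Ax)\}$ and by $(\mathbf 1,0)$, $(0,\mathbf 1)$, $(0,b)$. Define the seminorm
$$\rho_z(x)=\operatorname{dist}\big((x,zPx),\mathcal W\big).$$
It is invariant under adding constants to $x$. Also $\rho_z(x)\le C\|x\|$ and $\rho_z(x)\le\operatorname{dist}(Y_zx,\mathbb Cb)$.

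**Proposition 8.** Given $\varepsilon>0$, there is $\delta_0>0$ such that, for each $b$, the following holds with probability at least $1-\varepsilon$. For all $z\in Z$ and $|S|\le\delta_0n$, every subspace of dimension $k\ge1$ contains a unit vector $x$ with
$$\rho_z(x)+\|x_{S^c}\|\ge e^{-C\log^3(en/k)}.$$

*Proof.* Index the $2n$ coordinates by the disjoint union of the columns and the rows.

**Step 1: counting.** Let $1\le s\le\delta_0n$ and $\tau=(s/n)^2$. Let $\mathcal W'\supset\mathcal W$ have dimension at most $n+5s$. Call a set $U$ of $s$ columns and $s$ rows *loose* if each $u\in U$ admits $\xi\in\mathbb C^U$ with $\xi_u=1$ and $\operatorname{dist}(\xi,\mathcal W')\le\tau/2$. We claim that for any fixed $\alpha\in(0,1)$ and small enough $\delta_0$,
$$\#\{\text{loose sets}\}\le(2^{19}\alpha)^s\binom ns.\tag{2}$$

Put $q=\alpha/16$ and $p=s/(\alpha qn)$. Independently sample columns $S'$ at rate $p$ and rows $T'$ at rate $q$. Let $W=S'\sqcup T'$ and $R=[n]\setminus T'$. By (A2) and (1), for some $c=c(\alpha)$ the expected number of columns with $\|B_{R,j}\|<2c$ is at most $\alpha qn/2$.

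Call $j$ *weak* if $A_{R,j}$ is within $c$ of the span of $\{A_{R,j'}:j'\in S'\setminus\{j\}\}$. By Lemma 7 and $\mathbb P(|S'|>\beta n)\le p/\beta$, the expected number of weak columns outside $S'$ is at most $\frac34\alpha qn$ when $\delta_0$ is small. Weakness of $j$ is independent of whether $j\in S'$. So the expected number inside $S'$ is at most $\frac p{1-p}\cdot\frac34\alpha qn\le s$. With probability at least $1/2$ there are at most $2s$ of them.

On that event, impose at most $10s$ linear conditions on $\xi=(x,y)\in\mathbb C^W$:

- $5s$ conditions make $\operatorname{dist}(\xi,\mathcal W')$ equal to the distance to the graph, which is $\|(I+AA^*)^{-1/2}(Ax-y)\|$.
- $2s$ conditions give $\|Ax-y\|\le C\sqrt{n/s}\operatorname{dist}(\xi,\mathcal W')$ and $\|Ax\|\le C\sqrt{n/s}\,\|x\|$, since $s_{s+1}(A)^2\le Cn/s$.
- $2s$ conditions make $x$ vanish on the weak columns.
- Every other $x_j$ is a functional of $(Ax-y)_R$ of norm at most $1/c$. So by (F1), $s$ conditions give $\|x\|\le C\sqrt{n/s}\,\|Ax-y\|$.

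Together these give $\|\xi\|\le C(n/s)^{3/2}\operatorname{dist}(\xi,\mathcal W')$.

Let $d(W)$ be the largest dimension of a subspace of $\mathbb C^W$ on which $\operatorname{dist}(\xi,\mathcal W')\le\tau\|\xi\|$. For small $\delta_0$ we have shown $\mathbb P(d(W)\le10s)\ge1/2$. Since $d(W\cup U)\le d(W)+2s$, every $U$ satisfies
$$\mathbb P\big(U\subset W,\ d(W)\le12s\big)\ge(pq)^s/2.\tag{3}$$

Now fix $W$ with $d(W)\le12s$. We argue as in [FT]. For each loose $U\subset W$, take a minimal $D_U\subset W\setminus U$ meeting every other loose subset of $W$. By minimality, each $u\in D_U$ is the only element of $D_U$ in some loose subset of $W$. This gives $\xi^u\in\mathbb C^W$, within $\tau/2$ of $\mathcal W'$, whose restriction to $D_U$ is $e_u$.

The map $a\mapsto\sum a_u\xi^u$ does not decrease norms. Its projection on $\mathcal W'^\perp$ has squared Hilbert–Schmidt norm at most $|D_U|\tau^2/4$. By (F1), $\frac34|D_U|\le d(W)$, so $|D_U|\le16s$.

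We have $U'\cap D_U=\emptyset$ exactly when $U'=U$. Bollobás's set-pair inequality [Bo] bounds the number of such pairs, of sizes at most $2s$ and $16s$, by $\binom{18s}{2s}$. So $W$ contains at most $2^{18s}$ loose sets. With (3), this proves (2).

**Step 2: determined coordinates.** Apply (2) to $\mathcal W'=\mathcal W+\mathbb C^E$ for all $E$ with $|E|\le2s/\log(en/s)$. There are at most $e^{4s}$ such $E$. Outside an event of probability $\sum_s(2^{19}e^4\alpha)^s$, no set $S\sqcup\pi(S)$ with $1\le|S|\le\delta_0n$ is loose for any of them. Choose $\alpha$ to make this sum at most $\varepsilon$, and work outside that event.

For $1\le m=|S|\le\delta_0n$, let $F(S)$ be the set of $j\in S$ such that
$$|x_j|\le8\max(1,|z|^{-1})(n/m)^2\rho_z(x)\quad\text{for all }x\in\mathbb C^S.$$
Then
$$|F(S)|>\frac m{2\log(2en/m)}.\tag{4}$$
Otherwise $S_1=S\setminus F(S)$ has size at least $m/2$. The vectors $(x,zPx)$ would then show that $S_1\sqcup\pi(S_1)$ is loose for $E=F(S)\sqcup\pi(F(S))$.

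**Step 3: iteration.** Suppose $\rho_z(x)+\|x_{S^c}\|\le\theta\|x\|$ on a $k$-dimensional space. Put $\ell=\log(4en/k)$ and $N=\lceil2\ell^2\rceil$. We perform $N$ rounds, keeping the dimension at least $k/2$. As long as $\theta<1$, this forces $|S|\ge k/2$.

In each round $\rho_z(x_S)\le C\theta\|x\|$, so $|x_j|\le C(n/k)^2\theta\|x\|$ for $j\in F(S)$. By (F1), after losing at most $\lfloor k/2N\rfloor$ dimensions, we may replace $S$ by $S\setminus F(S)$ and $\theta$ by $e^{C\ell}\theta$.

By (4), after $N$ rounds $|S|\le n(1-1/2\ell)^N<k/2$. Hence the original $\theta$ is at least $e^{-C\ell N}$. ∎

## 4. One large cluster forces few clusters

**Lemma 9.** Given $0<\delta<1/2$, there is $\kappa>0$ such that the following holds with overwhelming probability. Whenever $\delta n\le|H|\le(1-\delta)n$, the matrix $A_{\pi(H),H^c}$ has at least $\kappa n$ singular values $\ge\kappa$.

*Proof.* By (A1) and $\operatorname{rank}(A-B)=o(n)$, it suffices to show that $B_{\pi(H),H^c}$ has mass at least $\kappa_0n$ for some $\kappa_0>0$.

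Let $N_\theta(R)=\{j:\|B_{R,j}\|^2>\theta\}$. For each $\sigma>0$ there are $\theta,\gamma>0$ such that a uniform $R$ of any given size in $[\sigma n,(1-\sigma)n]$ satisfies
$$\mathbb P\big(|N_\theta(R)|\le|R|+\gamma n\big)\le e^{-\gamma n}.\tag{5}$$

To prove this, sample rows independently at rate $p=|R|/n$, which costs a factor $n+1$. Let $g=\sum_j\phi(\|B_{R,j}\|^2)$, where $\phi$ rises linearly from $0$ at $\theta$ to $1$ at $2\theta$. Then $g\le|N_\theta(R)|$. By (1) and (A2), for small $\theta$,
$$\mathbb Eg\ge\big(1-(1-p)^2-\sigma^2/2\big)n\ge pn+\sigma^2n/2.$$
By (A1), deleting the rows of mass above a large constant lowers $g$ by at most $\sigma^2n/8$. The bounded differences inequality now gives (5).

Take $\theta_1,\gamma_1$ from (5) for $B^T$ and $\sigma=\delta/4$. Choose $\sigma_1<\min(\delta/8,\gamma_1/2)$ with $4\mathsf H(2\sigma_1)<\gamma_1$. Take $\theta_2,\gamma_2$ from (5) for $B$ and $\sigma_1$. Choose $\varepsilon<\min(\gamma_2,1/2)$ with $2\mathsf H(\varepsilon)<\gamma_2$. The following two statements hold with overwhelming probability.

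**(i)** *Start from any column set $D$ with $|D|\le2\sigma_1n$. Repeatedly add $j$ if row $\pi(j)$ of $B$ has mass at most $\theta_1$ outside the current set. The set never reaches size $m=\lfloor\delta n/2\rfloor$.*

The final set does not depend on the order of additions. Reveal $\pi|_D$. Then reveal partners of rows one at a time, always choosing an eligible row if there is one, until $m$ columns are known. The remaining set $J$ is a uniform $(n-m)$-subset of $D^c$.

If all chosen rows were eligible, at least $m-|D|$ rows have mass at most $\theta_1$ on $J$. So $J$ is exceptional in (5) for $B^T$. Conditioning $J$ to avoid $D$, and summing over $D$, each cost at most $e^{\mathsf H(2\sigma_1)n}$. This proves (i).

**(ii)** *$|H\,\triangle\,N_\theta(\pi H)|>\varepsilon n$ whenever $\theta\le\theta_2$ and $\sigma_1n\le|H|\le(1-\delta)n$.*

Otherwise $R=\pi H$ is exceptional in (5). Each such $R$ leaves at most $(n+1)e^{\mathsf H(\varepsilon)n}$ candidates for $H$, and each is mapped to $R$ with probability $\binom n{|R|}^{-1}$. This proves (ii).

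Now suppose $H_0=H$ has $\|B_{\pi H,H^c}\|_{HS}^2\le\kappa_0n$. While $|H_l|\ge\sigma_1n$, define
$$\vartheta_l=2\kappa_l/\varepsilon,\qquad H_{l+1}=H_l\cap N_{\vartheta_l}(\pi H_l),\qquad\kappa_{l+1}=\kappa_l+\vartheta_l.$$
Inductively, $|N_{\vartheta_l}(\pi H_l)\setminus H_l|\le\varepsilon n/2$, and the rows $\pi H_l$ have mass at most $\kappa_{l+1}n$ outside $H_{l+1}$. For small $\kappa_0$, (ii) shows that each step removes more than $\varepsilon n/2$ columns. So the process stops at some $L\le2/\varepsilon$.

For small $\kappa_0$, at most $\sigma_1n$ columns $j\in H_l\setminus H_{l+1}$, over all $l<L$, have a row $\pi(j)$ of mass above $\theta_1$ outside $H_{l+1}$. Let $D$ consist of these columns and $H_L$. The process in (i) then recovers all of $H_0$, a contradiction. ∎

**Lemma 10.** Given $\kappa>0$ and $\Gamma>1$, there are $\varepsilon,L>0$ with the following property. Let $\pi:S\to T$ be a uniform bijection between subsets of $[n]$. Fix $V\subset\mathbb C^S\oplus\mathbb C^T$ with $\dim V\le|S|-\kappa n$. With probability at least $1-\Gamma^{-n}$, all $x,y$ and $r>0$ with
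$$\operatorname{dist}((x,y),V)\le r\sqrt n,\qquad\sum_{j\in S}|y_{\pi(j)}-x_j|^2\le r^2n$$
satisfy $Q(x,Lr)\ge\varepsilon$.

*Proof.* The space $\{(y_{\pi(j)}-x_j)_j:(x,y)\in V\}$ has codimension at least $\kappa n$. Apply (F5) to the projection on its orthogonal complement. We get $J$ of size $m=\lfloor\kappa n/4\rfloor$ such that every $g$ in the space satisfies
$$\|g_J\|\le2\kappa^{-1/2}\|g_{S\setminus J}\|.\tag{6}$$

Fix $J$, at a cost $2^n$, and condition on $\pi|_{S\setminus J}$. Using only this information, choose $(x,y,r)$ with $Q(x,Lr)<\varepsilon$ that satisfies the hypotheses with the sum restricted to $S\setminus J$. If no such triple exists, the conclusion holds.

If (6) holds, the chosen triple satisfies $\sum_{j\in J}|y_{\pi(j)}-x_j|^2\le C_\kappa r^2n$. So for $L=L(\kappa)$, at least half of the rows in $\pi(J)$ are matched with error at most $Lr$. Each row has fewer than $\varepsilon n$ such partners. The conditional probability is therefore at most $2^m(2\varepsilon n/m)^{m/2}$. This is below $(2\Gamma)^{-n}$ for small $\varepsilon$. ∎

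**Proposition 11.** Given $0<\delta<1/2$, there is $K$ such that for each $z\in Z$ and $b\in\mathcal D$ the following holds with overwhelming probability. If $\operatorname{dist}(Y_zx,\mathbb Cb)\le r\sqrt n$ and $Q(x,r)\ge\delta$, then $K$ discs of radius $Kr$ contain all but $\delta n$ coordinates of $x$.

*Proof.* Work on the event of Lemma 9. Suppose a set $H$ with $\delta n\le|H|\le(1-\delta)n$ is divided into $k=O(1)$ classes, each lying in a disc of radius $kr$. Record the classes and their images under $\pi$. There are at most $(k+1)^{2n}$ records.

Put $S=H^c$ and $R=\pi H$. Below, *near* means within $O(r\sqrt n)$ of a subspace determined by the record. By (F1), $A$ is a matrix of bounded norm plus one of rank at most $\kappa n/8$.

The vectors $x_H$ and $(Ax)_R$ are near subspaces of dimension $O(1)$. Hence $A_{R,S}x_S=(Ax)_R-A_{R,H}x_H$ is near one of dimension $\kappa n/8+O(1)$. By (F4), $x_S$ is near one of dimension $|S|-7\kappa n/8+O(1)$. So $(x,Ax/z)$ is near a subspace $V$ with $\dim V\le|S|-\kappa n/2$.

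Consider $S'\subset S$ with $|S'|\ge|S|-\kappa n/4$, and a row set $T'$ of the same size avoiding $\operatorname{supp}b$. Conditionally on $\pi S'=T'$, apply Lemma 10 to the coordinate projection of $V$, with parameters $\kappa/4$ and $\Gamma=8(k+1)^2$. Take a union bound over records, $S'$ and $T'$. We find that every such $S'$ whose image avoids $\operatorname{supp}b$ has $\varepsilon n$ coordinates in a disc of radius $O(r)$.

Removing such discs greedily, we cover at least $\kappa n/5$ further coordinates by $O(1)$ discs of radius $O(r)$. Starting from $k=1$, at most $5/\kappa$ repetitions finish the proof. ∎

## 5. Proof of Theorem 1(b)

**Lemma 12.** There are $k_0,C$ such that for each $z\in Z$ and $k_0\le k\le n$, with $\theta=e^{-C\log^3(en/k)}$, the following holds with probability at least $0.99$. If $\dim\mathcal K\ge k$ and $\|Y_zx\|\le\theta\|x\|$ on $\mathcal K$, then
$$d(i,j):=\|\Pi_{\mathcal K}(e_i-e_j)\|\ge\theta$$
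for at least $99\%$ of the pairs $i\ne j$.

*Proof.* Take $b=0$. Work on the events of Proposition 8 with $\varepsilon=1/200$ and of Proposition 11 with $\delta=\min(1/200,\delta_0/4)$. If the conclusion fails, some $d$-ball of radius $\theta$ has at least $n/100$ points.

Let $x$ be a standard complex Gaussian vector in $\mathcal K$, so that $x_i-x_j$ has variance $d(i,j)^2$. By Markov's inequality, with probability at least $1/2$ Proposition 11 applies to $x$ with $r=10\theta$. In that case all but $\delta_0n/2$ indices $j$ have at least $\delta n/K$ indices $i$ with $|x_i-x_j|\le20K\theta$.

Let $S$ be the set of $j$ whose $d$-ball of radius $L\theta$ has fewer than $n/L$ points. If $|S|>\delta_0n$, then counting such pairs $(i,j)$ with $j\in S$, in expectation, gives
$$\frac{\delta}{4K}\le\frac1L+\frac{400K^2}{L^2}.$$
So $|S|\le\delta_0n$ for a large constant $L$.

The set $S^c$ is covered by at most $L$ balls of radius $2L\theta$. Vectors of $\mathcal K$ vanishing at their centres satisfy $|x_j|\le2L\theta\|x\|$ on $S^c$. By (F1), for $k\ge4L$ we get $\|x_{S^c}\|=O(\theta\sqrt{n/k})\|x\|$ on a subspace of dimension at least $k/2$. For large $C$ this contradicts Proposition 8. ∎

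Let $w=e_i-e_j$ for an independent uniform pair $i\ne j$. Put
$$P'=P(I-ww^T),\qquad Y_z'=A-zP'=Y_z+z(Pw)w^T.$$
Then $P'$ is uniform and independent of $w$, while $Pw$ is uniform and independent of $P$. For unit vectors $u,v$,
$$|z|\,|u^TPw|\,|w^Tv|\le\|Y_z^Tu\|+\|Y_z'v\|.\tag{7}$$

Let $\eta_k=\min(\theta,\theta^2\min_Z|z|/3)$, and let $N_k$ count the singular values of $Y_z$ in $[0,\eta_k]$. If $N_k>k$, then $Y'_z$ has at least $k$ such singular values. Lemma 12 for $Y_z^T$ and $Y'_z$ then contradicts (7), outside an event of probability $0.04$. Hence $\mathbb P(N_k>k)\le0.04$.

A transposition changes $N_k$ by at most one, so the exposure martingale gives $\operatorname{Var}N_k\le n$. Therefore $\mathbb EN_k\le k+2\sqrt n$. Taking the least $k\ge k_0$ with $\eta_k\ge\eta$ proves (b). If there is no such $k$, then $\eta$ is bounded below and (b) is trivial. ∎

## 6. Families of null vectors have no large cluster

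Put $t=e^{-n^{1/4}}$. We apply the preceding results on a compact neighbourhood $Z'\not\ni0$ of $Z$. Let $\mathcal G=Z'\cap n^{-7}\mathbb Z[\mathrm i]$, and let $\mathcal G_z$ consist of its points within $n^{-6}$ of $z\in Z$. Since $|\mathcal G_z|>2n$, every matrix of order at most $2n$ has a regular point in $\mathcal G_z$.

A *colouring* is a map $X:[n]\to\{0,\dots,K\}$. Its *type* is the list $(n_0,\dots,n_K)$ of class sizes, and $\mathcal T(X)$ is the number of colourings of that type. Put $S_0=X^{-1}(0)$. A vector $y$ is *$r$-flat* if $|y_i-y_j|\le r$ whenever $X_i=X_j\ne0$.

**Lemma 13.** Given $0<\varepsilon<1$, there is $\gamma>0$, independent of $K$, with the following property. For fixed $K$, any $r\in[t,1]$ and any type with $n_0\le\gamma n$, all but an $e^{-\gamma n}$ fraction of the colourings of that type satisfy
$$Q(Ay,r)\le Q(y,\Lambda^2r)+\varepsilon\quad\text{for all $r$-flat $y$ with }\|y\|\le n.$$

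*Proof.* Condition on $S_0$. For a violating $y$, round its class values to points $c_1,\dots,c_K$ of $r\mathbb Z[\mathrm i]$. Round the centre of a best disc for $Ay$ to $c_*$. Fix these numbers and $q=Q(Ay,r)>\varepsilon$. There are $e^{o(n)}$ choices.

At a polynomial cost, make the colours outside $S_0$ independent, with the prescribed frequencies. If $\gamma\le\varepsilon/2$, each $c_{X_j}$ falls in any given disc of radius $\Lambda^2r/2$ with probability at most $q(1-\varepsilon/2)$.

Let $\mathcal E$ be the event that some $y$ has $|y_j-c_{X_j}|\le2r$ outside $S_0$ and $|(Ay)_i-c_*|\le2r$ on a set $R$ of $qn$ rows. On $\mathcal E$, fix such $y$ and $R$.

Choose $0<\lambda<1/3$ with $(1-\varepsilon/2)^{1-3\lambda}\varepsilon^{-3\lambda}\le e^{-\varepsilon/4}$. By (A2) and Lemma 7 for $A^T$, there are $c,\beta\in(0,1)$ such that any subspace of dimension at most $\beta n$ is within $c$ of at most $\lambda\varepsilon n/2$ rows of $A$.

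Sample a list $I$ of $m=\lfloor\beta n\rfloor$ independent uniform rows. Call $I$ *good* if $A_I$ has at least $(1-2\lambda)m$ singular values $\ge1/\Lambda$. Given $I\subset R$, with probability at least $1/2$ all but $\lambda m$ of the rows are at distance at least $c$ from the span of their predecessors. These rows span volume at least $c^m$, so $I$ is good, as in (F3). Thus
$$\mathbb P(\mathcal E,\ I\subset R,\ I\text{ good})\ge\tfrac12q^m\,\mathbb P(\mathcal E).$$

For an upper bound we use Odlyzko's conditioning argument [Od]. Fix a good $I$, and let $\Pi$ project away from the range of $A_{I,S_0}$. The event above implies
$$\big\|\Pi A_{I,S_0^c}(c_{X_j})_j-c_*\Pi\mathbf 1\big\|\le n^2r.$$
If $\gamma\le\lambda\beta/2$, then by (F2) some $d=\lceil(1-3\lambda)m\rceil$ columns of $\Pi A_{I,S_0^c}$ have least singular value at least $1/(n\Lambda)$. Given the other colours, each of these $d$ variables is confined to a disc of radius $2n^3\Lambda r\le\Lambda^2r/2$. Hence
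$$\mathbb P(\mathcal E)\le2q^{d-m}(1-\varepsilon/2)^d\le2e^{-\varepsilon m/4}.$$
Taking also $\gamma\le\varepsilon\beta/8$ finishes the proof. ∎

**Lemma 14.** Fix $K$, a colouring $X$, $r\in[t,1]$, $\zeta\in\mathcal G$ and $b\in\mathcal D$. The following two conditions hold together with probability at most $e^{o(n)}\binom n{n_0}/\mathcal T(X)$:

- $\zeta$ is regular for $M_{S_0,S_0}$;
- some $r$-flat unit vector $x$ has $\operatorname{dist}(Y_\zeta x,\mathbb Cb)\le r$, and its values on distinct nonzero colours are at least $\Lambda^2r$ apart.

*Proof.* Condition on $\pi|_{S_0}$, which determines the rows of $M$ indexed by $S_0$. The vector $(M-\zeta)_{S_0,S_0}x_{S_0}$ is within $Cnr$ of a known subspace of dimension at most $K+1$.

Let $R$ be the set of rows outside $\pi S_0\cup\operatorname{supp}b$. By (F3) and (F4), $(Ax)_R$ is within $n^2\Lambda r$ of a known subspace of dimension $o(n)$. Take the coordinate set $J$ that (F2) gives for this subspace.

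Round the class values of $x$ to $c_1,\dots,c_K\in r\mathbb Z[\mathrm i]$. Give row $i$ the colour $X'_i=X_{\pi^{-1}(i)}$. Then $(Ax)_i=\zeta c_{X'_i}+O(r)$ on $R$.

Suppose two outcomes have the same $c_l$ and the same $X'|_J$. Their vectors $(Ax)_R$ then differ by at most $n^4\Lambda r=o(\Lambda^2r)$, so they have the same $X'|_R$. Hence only $e^{o(n)}$ row colourings are possible. Each has conditional probability at most
$$\frac{\prod_{l\ge1}n_l!}{(n-n_0)!}=\frac{\binom n{n_0}}{\mathcal T(X)}.\qquad∎$$

A **null family** at $z$, for $b$, is a family of unit vectors $(x^\zeta)_{\zeta\in\mathcal G_z}$ such that for all $i,j,\zeta,\zeta'$,
$$\operatorname{dist}(Y_\zeta x^\zeta,\mathbb Cb)\le t,\qquad|x_i^\zeta-x_j^\zeta|\le2|x_i^{\zeta'}-x_j^{\zeta'}|.\tag{8}$$
Let $\bar a=\mathbf 1^TA\mathbf 1/n$.

**Proposition 15.** Fix $0<\delta<1/2$. With probability $1-o(1)$, uniformly in $b\in\mathcal D$, every null family at every $z\in Z$ with $|z-\bar a|\ge1/n$ satisfies $Q(x^\zeta,t)<\delta$ for all $\zeta\in\mathcal G_z$.

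*Proof.* Fix $\varepsilon_0>0$ and work on the corresponding event of Proposition 8. Suppose a member $x=x^{\zeta_0}$ has $Q(x,t)\ge\delta$.

For any fixed $p\le\delta$, Proposition 11 holds simultaneously on $\mathcal G$ with overwhelming probability. With (8), it gives a *$p$-partition*: $K(p)$ classes, covering all but $pn$ indices, on each of which every $x^\zeta$ varies by $O(t)$. We use three values of $p$. Write $t_h=e^{-\log^hn}$.

**Step 1: two separated classes.** Take a $\min(\delta,\delta_0/2)$-partition, with $K_0$ classes, and put $m_0=\delta_0/2K_0$. The classes of size at least $m_0n$ cover all but $\delta_0n$ indices. We claim that two of them, $C_1$ and $C_2$, have representatives whose $x$-values differ by at least $t_4$.

Otherwise Proposition 8 with $k=1$, applied to $x-c\mathbf 1$, gives $\|x-c\mathbf 1\|\le n^{-10}$ for some $c\in\mathbb C$. But $|\mathbf 1^TY_{\zeta_0}x|\le\sqrt n\,t$, since $\mathbf 1^Tb=0$, whereas
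$$|\mathbf 1^TY_{\zeta_0}c\mathbf 1|=n|c|\,|\bar a-\zeta_0|\ge\frac1{4\sqrt n}.$$
As $\|Y_{\zeta_0}\|=O(\sqrt n)$, this is a contradiction.

**Step 2: a chain of vectors.** Take a $\min(\delta,m_0/2)$-partition, with $k-1$ classes, and distinct $\zeta_1,\dots,\zeta_k\in\mathcal G_z$. Define
$$y_l=\sum_{a=1}^k\alpha_a\zeta_a^{-l}x^{\zeta_a}\qquad(0\le l<k),$$
where the unit vector $\alpha$ is chosen so that $y_0$ vanishes at one point of each class. Then:

- $y_0=O(t)$ on all but $m_0n/2$ coordinates;
- $Ay_{l+1}=Py_l+O(t)$ outside $\operatorname{supp}b$;
- some $y_l$ separates $C_1$ from $C_2$ by at least $n^{-C}t_4$.

The last statement holds because every $x^{\zeta_a}$ separates them by at least $t_4/4$, and the Vandermonde matrix $(\zeta_a^{-l})$ has an inverse of norm $n^{O(1)}$.

**Step 3: an exceptional colouring.** Take $\gamma$ from Lemma 13 with $\varepsilon=m_0/4k$. Take a $p$-partition, with $K$ classes, where $p\le\min(\delta,\gamma)$ and $\mathsf H(p)<\gamma/2$.

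By pigeonholing, there is an integer $h\in[5,5+K^2]$ such that no distance between the $x$-values of class representatives lies in $(t_{h+1},t_h]$. Merge the classes whose representatives are within $t_{h+1}$, and colour the uncovered indices $0$. For the resulting colouring $X$, every $x^\zeta$ is $3t_{h+1}$-flat, with distinct nonzero colours at least $t_h/3$ apart.

Put $r_l=\Lambda^{3l+1}t_{h+1}$ and $q_l=Q(y_l,r_l)$. Every $y_l$ is $r_0$-flat and has bounded norm. By Step 2, $q_0\ge1-m_0/2$, while some $q_l\le1-m_0$. So $q_{l+1}\le q_l-m_0/2k$ for some $l$. For this $l$,
$$Q(Ay_{l+1},2r_l)\ge q_l-2/n>Q(y_{l+1},2\Lambda^2r_l)+m_0/4k.$$
Thus $X$ is exceptional in Lemma 13 with $r=2r_l$.

On the other hand, some $\zeta\in\mathcal G_z$ is regular for $M_{S_0,S_0}$. So the event of Lemma 14 occurs for $X$, $\zeta$ and $r=r_0$. Summing over $h$, $l$, $\zeta$, types and exceptional colourings bounds the probability by $e^{(\mathsf H(p)-\gamma+o(1))n}=o(1)$.

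The total failure probability is at most $\varepsilon_0+o(1)$, and $\varepsilon_0$ was arbitrary. ∎

## 7. Proof of Theorem 1(a)

We may assume $Z$ has positive area. Let $z$ be uniform on $Z$, independent of everything else. Put $\eta=e^{-n^{1/3}}$ and
$$G(\zeta)=(M-\zeta)^{-1},\qquad\varphi_{ij}(\zeta)=1+\zeta(e_i-e_j)^TG(\zeta)(e_i-e_j).$$

**Step 1: stability in the shift.** Consider the functions $\varphi_{ij}$ and $a^TGa'$, where $a,a'\in\mathcal D\cup\{e_1,\dots,e_n\}$. These are $O(n^4)$ rational functions of degree at most $n$. Ignore those that vanish identically. With probability $1-o(1)$, the point $z$ is at distance at least $n^{-4}$ from all their zeros and poles, and $|z-\bar a|\ge1/n$.

On this event, the modulus of each function changes by a factor $1+O(1/n)$ over $\mathcal G_z\cup\{z\}$. In particular, the vectors $G(\zeta)a/\|G(\zeta)a\|$, for $a\ne0$, satisfy the second condition in (8).

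**Step 2: a transposition removes near-singularity.** Suppose $s_n(Y_z)\le t^3$. The longest column $G(z)e_l$ has norm at least $t^{-3}/\sqrt n$. So the normalized vectors $G(\zeta)e_l$ form a null family for $b=0$.

Fix $\delta>0$. By Proposition 15 and Step 1, outside an event of probability $o(1)$ we obtain a unit vector $v$ with
$$\|Y_zv\|\le\sqrt n\,t^3,\qquad Q(v,t/4)<\delta.$$
Apply this to $Y_z^T$ and to $Y_z'$, obtaining $u$ and $v$. Outside a further event of probability $2\delta$, both $|u^TPw|$ and $|w^Tv|$ exceed $t/4$, which contradicts (7). As $\delta$ is arbitrary,
$$\mathbb P\big(s_n(Y_z)\le t^3,\ s_n(Y_z')\le t^3\big)=o(1).\tag{9}$$

**Step 3: many small values of $\varphi_{ij}$.** Suppose that $\mathbb P(s_n(Y_z)\le\eta)\ge\varepsilon$ along a subsequence. By (9), with probability at least $\varepsilon/2$ we have $s_n(Y_z)>t^3$ and $s_n(Y'_z)\le\eta$. On this event the Sherman–Morrison formula for $P^{-1}Y_z'=M-z+zww^T$ gives
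$$|\varphi_{ij}(z)|\le Ct^{-6}\eta\le\sqrt\eta.$$

So the graph of pairs with $|\varphi_{ij}(z)|\le\sqrt\eta$ has expected density at least $\varepsilon/2$. Choose a new independent uniform pair $i\ne i'$, and let $H$ be its common neighbourhood. Note that $i,i'\notin H$. By Cauchy–Schwarz,
$$\mathbb P\big(|H|\ge\varepsilon^2n/10\big)\ge\varepsilon^2/8.\tag{10}$$
We show that this probability is in fact $o(1)$.

**Step 4: a system that does not involve $\pi|_H$.** Now put $w=e_i-e_{i'}$. For $\zeta\in\mathcal G_z$, let
$$x=G(\zeta)w,\qquad y=G(\zeta)^Tw,\qquad\tilde y=Py,\qquad g=G_{ii}(\zeta)-G_{i'i'}(\zeta).$$
Since $\varphi_{ij}-\varphi_{i'j}=\zeta(g-x_j-y_j)$, Step 1 gives $x_j+y_j=g+O(\sqrt\eta)$ on $H$, for every $\zeta\in\mathcal G_z$. Also $Ax=\zeta Px+Pw$ and $A^T\tilde y=\zeta y+w$. Hence

$$\begin{aligned}
(Ax)_{\pi(j)}-\zeta x_j&=w_j&&(j\notin H),\\
(A^T\tilde y)_j-\zeta\tilde y_{\pi(j)}&=w_j&&(j\notin H),\\
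-(A^T\tilde y)_j-\zeta x_j&=-\zeta g+O(\sqrt\eta)&&(j\in H),\\
-(Ax)_l-\zeta\tilde y_l&=-\zeta g+O(\sqrt\eta)&&(l\in\pi H).
\end{aligned}$$

Each coordinate of $(x,\tilde y)$ is multiplied by $\zeta$ exactly once on the left. So the left side is $(N-\zeta)(x,\tilde y)$, for a $2n\times2n$ matrix $N$ that depends only on $H$ and $\pi|_{H^c}$. The right side is within $O(\sqrt{n\eta})$ of a two-dimensional space determined by these data and $w$.

Choose $\zeta\in\mathcal G_z$ regular for $N$. By (F3) and (F4), the vector $(x_H,(Ax)_{\pi H}/\zeta)$ is within $\eta^{1/3}$ of a subspace of dimension $o(n)$. This subspace is determined by $i,i',H,\zeta$ and $\pi|_{H^c}$. Moreover $(Ax)_{\pi(j)}/\zeta=x_j$ on $H$.

Apply Lemma 10 conditionally on $\pi|_{H^c}$, with $\kappa=\varepsilon^2/20$ and $\Gamma=4$. Take a union bound over $i,i',\zeta$ and all $H$ with $|H|\ge\varepsilon^2n/10$. Outside an event of probability $o(1)$, the event in (10) then implies $Q(x,L\eta^{1/3})\ge\varepsilon'$ for a constant $\varepsilon'>0$. Since $\|x\|\ge c/\sqrt n$, it follows that $Q(x/\|x\|,t)\ge\varepsilon'$.

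But the normalized vectors $G(\zeta)w$ form a null family for $b=Pw$, and $Pw$ is independent of $\pi$. By Proposition 15, this has probability $o(1)$, contradicting (10). ∎

## 8. Convergence of the eigenvalues

**Proof of Theorem 2.** Pass to an almost surely admissible subsequence. Replace $M_n$ by $P_nM_n$, with $P_n$ independent and uniform, which does not change its law. Write
$$U_n(z):=\frac1n\log|\det(M_n-z)|=\int\log\max(s,\eta)\,d\nu_{M_n-z}(s)-D_{n,\eta}(z),$$
where $D_{n,\eta}(z)=\int_0^\eta\nu_{M_n-z}([0,u])\,du/u$.

Condition on the original sequence. By Theorem 1(a), the part of $D_{n,\eta}$ with $u<e^{-n^{1/3}}$ vanishes outside a set of $(\omega,z)$ of measure $o(1)$. By Theorem 1(b), the rest has expectation $o_{\eta\to0}(1)+O(n^{-1/6})$. Removing the conditioning by Fatou's lemma and dominated convergence gives
$$\lim_{\eta\to0}\limsup_n\int_Z\mathbb E\min(1,D_{n,\eta})\,d^2z=0.$$

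For fixed $\eta$, the first term of $U_n$ converges in probability, because $\|M_n\|_{HS}^2/n$ is almost surely bounded. Thus $U_n\to U:=\int\log s\,d\nu_z$ locally in measure. Along a further subsequence the convergence holds for almost every $(\omega,z)$.

By Schur's inequality, the measures $\mu_{M_n}$ almost surely have bounded second moments. So they are tight, and along any weakly convergent subsequence their potentials converge in $L^1_{\rm loc}$ to the potential of the limit. Every limit point therefore has potential $U$, which determines it. ∎

**Proof of Corollary 3.** Let $E^\pm$ be the $n\times m$ incidence matrices between vertices and outgoing or incoming half-edges. The ratio $m/n$ converges. The adjacency matrix $E^+P(E^-)^T$ has the same nonzero eigenvalues as $PA$, where $A=(E^-)^TE^+$.

This $A$ is a direct sum of $d_v^-\times d_v^+$ all-ones blocks. For the random walk, divide block $v$ by $d_v^+$. The nonzero squared singular values are $d_v^-d_v^+$ or $d_v^-/d_v^+$, which gives (A1). Uniform integrability and $d_v^\pm\ge2$ give (A2).

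Zeroing the blocks with $d_v^+d_v^->L$ changes $A$ by rank $O(n/L)$. For the truncated matrix, the $*$-moments of $PA$ are averages of bounded local statistics. They converge by the standard local convergence of the configuration model to a Galton–Watson tree. By interlacing, $\nu_{PA-z}$ converges, and Theorem 2 applies.

For bounded degrees the model is simple with probability bounded below, and it is then uniform. ∎

**Proof of Corollary 4.** Take $B=A$. Condition (A1) is clear. Let $m_k=\int s^k\,d\nu$, so that $m_4>m_2^2$.

To prove (A2), suppose row $i$ has mass less than a small $c$ outside the entry $(i,j)$. After discarding $o(n)$ rows, we may assume that row $i$ and column $j$ have mass $m_2+o(1)$, and that $\|AA^*e_i\|^2=m_4+o(1)$. Here we use that a column contains only $O(1)$ entries of squared modulus above $m_2/2$. Then
$$\sqrt{m_4}\le|A_{ij}|\,\|Ae_j\|+O(\sqrt c)+o(1)\le m_2+O(\sqrt c)+o(1).$$
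This is false for small $c$, so (A2) holds.

Up to conjugation, $PA$ has the law of $a=PA'$, where $A'=P_1AP_2$ with independent uniform $P_1,P_2$. Cut a word in $a,a^*$ into maximal alternating pieces, and subtract $m_{2k}$ from each piece of even length $2k$. The resulting product alternates between $P^{\pm1}$ and polynomials in $A',A'^*$. Every factor has diagonal tending to zero in normalized Hilbert–Schmidt norm. For even pieces this is the hypothesis, and for odd pieces it follows by averaging over $P_1,P_2$.

By [ACDGM, Theorem 1.2], independent, norm-bounded, permutation-invariant families are asymptotically free over the diagonal. In particular, such alternating products have normalized trace tending to zero in probability. These relations determine all limiting $*$-moments by induction on length. The same relations hold for $u'(uh)$, where $u'$ is another free Haar unitary, and this element has the $*$-distribution of $uh$. Hence $\nu_{PA-z}$ tends to the law of $|uh-z|$, and Theorem 2 applies.

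Finally, $\sum a_lP_l$ has exchangeable rows. Nontrivial words in the $P_l$ have $o(n)$ fixed points in probability [Ni], which gives the hypotheses along almost sure subsequences. Here $m_4-m_2^2=\sum_{l\ne l'}|a_la_{l'}|^2>0$. ∎

**Proof of Corollary 5.** The vector $f$ contributes a rank-one matrix of mass $O(n)$, so it suffices to check the hypotheses of Theorem 2 for $f=0$. By Scheffé's lemma, $\|X\|^2/n\to1$ in $L^1$. So the quadratic form hypothesis holds in $L^1$, uniformly in $H$.

As in [NV], replace the rows one at a time, here by Gaussian rows. Fix $\eta>0$. In $\log\det((M_n-z)^*(M_n-z)+\eta)$, row $i$ contributes $\log(1+y^*Hy)$, where $y=\bar X/\sqrt n-\bar ze_i$ and $0\le H\le1/\eta$ depends only on the other rows. For either row law,
$$y^*Hy=\operatorname{tr}H/n+|z|^2H_{ii}+o(1)\quad\text{in }L^1.$$
The cross term is handled by applying the hypothesis to a rank-one matrix.

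So for every $\eta>0$, $\mathbb E\int\log(s^2+\eta)\,d\nu_{M_n-z}$ has the same limit as for the Ginibre ensemble. These transforms determine the measure, and $\nu_{M_n-z}$ concentrates because the rows are independent [BC]. Hence $\nu_{M_n-z}$ has the Ginibre limit, whose logarithmic integral is the potential of the circular law. At $z=0$ the second moments also converge, which gives (A1).

Taking $H$ diagonal with random signs gives $\mathbb E\max_j|X_j|^2=o(n)$. This proves (A2) for rows. Taking suitable deterministic signs gives $\sum_j\big|\mathbb E|X_j|^2-1\big|=o(n)$. For $\varepsilon_n\to0$ slowly, the matrix entries of squared modulus above $\varepsilon_n$ have total expected mass $o(n)$. In all but $o(n)$ columns, the remaining mass has mean $1+o(1)$ and variance $O(\varepsilon_n)$. This proves (A2) for columns.

For 4-wise independent signs, $\operatorname{Var}(X^*HX)\le2n$. A uniform $d$-subset can be coupled to a Bernoulli$(d/n)$ set with expected symmetric difference $O(\sqrt d)$. The standardized vectors then satisfy $\mathbb E\|X-X'\|^2=O(n/\sqrt d)$, and $\operatorname{Var}(X'^*HX'/n)=O(1/d)$. This verifies both examples. ∎

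**Proof of Corollary 6.** Under exactly these hypotheses, [ACW, Theorem 2.1] states that $\nu_{M_n-z}$ converges to the Ginibre limit for every $z$. Since $\|M_n\|_{HS}^2=n$, the case $z=0$ gives (A1). Every row and column has mass with mean $1$ and variance $o(1)$, and all entries are $o(1)$. This gives (A2), and Theorem 2 applies. ∎
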